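\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\divi}{div}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
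\newtheorem{step}{Step}[theorem]
\renewcommand{\thestep}{\arabic{step}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Pluricanonical maps and large fundamental groups]{Pluricanonical Maps and Large Fundamental Groups via Basis Type Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1993, Koll\'ar gave an effective bound, exponential in the dimension $n$, for the birationality of pluricanonical maps of varieties of general type with generically large algebraic fundamental group. We prove a sublinear bound: the $m$th pluricanonical map is birational for all $m\ge 27n^{0.853}$, and for all $m\ge 4n^{0.461}+2$ when the canonical bundle is nef. In large dimension, both numbers are smaller than the one that Fujita's conjecture predicts for ample canonical bundles. The proof is a version of the Angehrn--Siu induction for basis type divisors, in which the part of a divisor that is not used up at one step remains available at all later steps. Whether there is a bound independent of $n$ remains open.
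\end{abstract}

\maketitle

\section{Introduction}

Every smooth complex projective variety $X$ comes with a sequence of rational maps to projective space. These are the \textsl{pluricanonical maps}, defined by the linear systems $\lvert mK_X\rvert$. The variety $X$ is \textsl{of general type} if one of them is birational onto its image, in which case all but finitely many are. To use these maps, one needs to answer the following:

\begin{question}\label{q:which}
Let $X$ be a variety of general type of dimension $n$. For which $m$ is $\lvert mK_X\rvert$ birational?
\end{question}

Hacon--M\textsuperscript{c}Kernan, Takayama, and Tsuji showed that it suffices for $m$ to exceed a constant depending only on $n$ \cite{HM06,Tak06,Tsu07}. By examples of Esser, Totaro, and Wang, this constant grows at least doubly exponentially \cite{ETW23}. The answer is very different when $X$ has a generically finite map to an abelian variety. In that case $m\ge3$ suffices, by a theorem of Jiang, Lahoz, and Tirabassi \cite{JLT13} that builds on work of Chen and Hacon \cite{CH01}.

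Koll\'ar introduced a non-abelian version of this last condition. A variety has \textsl{generically large algebraic fundamental group} if every positive-dimensional subvariety through a very general point contributes an infinite subgroup to $\widehat{\pi}_1(X)$; see Definition~\ref{def:large}. This class also contains, for example, the smooth compact quotients of bounded symmetric domains, which often have no nonconstant maps to abelian varieties. For varieties of general type in this class, Koll\'ar proved that $\lvert 2K_X\rvert$ is nonempty, and that $\lvert mK_X\rvert$ is birational beyond an explicit bound that is exponential in $n$ \cite{Kol93}, \cite[Ch.\ 16]{Kol95}. On the other hand, when $K_X$ is ample, Fujita's conjecture \cite{Fuj87} predicts that $m\ge n+3$ suffices. This leads to:

\begin{question}\label{q:growth}
For varieties of general type with generically large algebraic fundamental group, how does the answer to Question~\ref{q:which} grow with $n$? Is it at most linear? Is it bounded?
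\end{question}

We know of no earlier bound in this setting that is linear in $n$. Our first result shows that the growth is in fact sublinear. Below, $\beta=0.8526\ldots$ is the real solution of $\beta e^\beta=2$.

\begin{alphthm}\label{thm:main}
Let $X$ be a smooth complex projective variety of general type and of dimension $n$, with generically large algebraic fundamental group. Then $\lvert mK_X\rvert$ is birational for every integer $m\ge 27n^{\beta}$.
\end{alphthm}

There is no assumption here on the singularities or the index of a minimal model of $X$. When $X$ is itself minimal, the exponent drops below $\frac12$. Set $\alpha=\beta/(1+\beta)=0.4602\ldots$.

\begin{alphthm}\label{thm:nef}
In the situation of Theorem~\ref{thm:main}, suppose that $K_X$ is nef. Then $\lvert mK_X\rvert$ is birational for every integer $m\ge 4n^{\alpha}+2$.
\end{alphthm}

This is less than $n+2$ for all $n\ge14$. Such a bound cannot come from a result valid for all adjoint systems $\lvert K_X+mL\rvert$, since on projective space these can be empty for $m\le n$.

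\begin{remark}
We do not answer the last part of Question~\ref{q:growth}. See Remark~\ref{rem:limit} for the limit of our method.
\end{remark}

The fundamental group enters the proofs only through the inequality $\vol(Z)\ge d!/2^d$ for the canonical volume of a $d$-dimensional subvariety $Z$ through a very general point (Proposition~\ref{prop:severi}). The main ingredient is the following criterion, which holds for all varieties of general type.

\begin{alphthm}\label{thm:criterion}
Let $X$ be a smooth complex projective variety of general type and of dimension $n$. Let $v_1,\ldots,v_n$ be positive numbers such that $\vol(Z)\ge v_d^{\,d}$ for every subvariety $Z\subseteq X$ of dimension $d\ge1$ through a very general point. For $s\in\RR$, set
\[
\rho(s)\coloneqq\min_{1\le d\le n}\ \frac{d}{d+1}\bigl(d+v_d\,e^{s/d}\bigr).
\]
Then $\lvert mK_X\rvert$ is birational for every integer
\[
m>\exp\int_0^\infty\frac{ds}{\rho(s)}.
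\]
\end{alphthm}

The closest earlier results are those in \cite{HM06,Tak06,Tsu07}. They cut down a log canonical center step by step, following Angehrn and Siu \cite{AS95}, and use subadjunction to bound the degree of each center from below. Each step multiplies $m$ by roughly $1+d/v_d$. When $v_d$ is proportional to $d$, the outcome is exponential in $n$, while Theorem~\ref{thm:criterion} gives a power of $n$.

The loss in the usual induction is that each step starts afresh. Helmke reduced this loss by keeping track of the multiplicity already gained at a fixed point \cite{Hel97}, at the price of having to control singular centers. We instead use the basis type divisors of Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}, and we postpone the choice of bases. As in the work of Abban and Zhuang \cite{AZ22}, a basis can be compatible with two filtrations at once. One filtration preserves the centers found so far, and the other is free to be used later. A count of monomials, like the one in K.\ Fujita's volume bound \cite{Fuj18}, then measures how much of the earlier divisors is left over on the current center. This leftover helps twice. It shortens the next step, and it appears as an extra term in subadjunction, which forces the center to have larger degree. We recall that averages over bases have also been used in recent work on Fujita's freeness conjecture, although we use no result from that work.

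\subsection{Outline}
In \S\ref{s:prelim}, we collect background material and prove that log canonicity along a center does not depend on how a divisor is extended from that center. In \S\ref{s:volume}, we bound volumes from below and deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:criterion}. We construct a chain of centers in \S\ref{s:construct}, and estimate the leftover in \S\ref{s:estimates}. Theorems~\ref{thm:nef} and~\ref{thm:criterion} are proved in \S\ref{s:proofs}.

\subsection{Notation and conventions}
We work over $\CC$ and follow \cite{Laz04,Kol13}. Varieties are irreducible and reduced. For a variety $Z$, we write $\vol(Z)$ for the volume of the canonical bundle of a smooth projective model of $Z$. We write $P_m(Y)=h^0(Y,mK_Y)$. A statement holds for subvarieties \textsl{through a very general point} if it holds for all subvarieties not contained in a fixed countable union of proper closed subsets.

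\section{Preliminaries}\label{s:prelim}

\subsection{Large fundamental groups}

\begin{definition}[see {\cite[Ch.\ 4]{Kol95}}]\label{def:large}
A smooth projective variety $X$ has \textsl{generically large algebraic fundamental group} if, for every positive-dimensional subvariety $Z$ through a very general point, the image of $\widehat\pi_1(\widetilde Z)\to\widehat\pi_1(X)$ is infinite. Here $\widetilde Z$ is the normalization of $Z$ or, equivalently, a resolution of $Z$.
\end{definition}

This property is a birational invariant. It passes to resolutions of subvarieties through a very general point, as does the property of being of general type. We will use the following two results.

\begin{theorem}[Koll\'ar; see {\cite[Chs.\ 15 and 16]{Kol95}, \cite[Thm.\ 11.2.23]{Laz04}}]\label{thm:kollar}
Let $Y$ be a smooth projective variety of general type. If $Y'\to Y$ is a connected \'etale cover of degree $N$, then $P_2(Y')=N\cdot P_2(Y)$. If $Y$ has generically large algebraic fundamental group, then $P_2(Y)\ge1$.
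\end{theorem}

\begin{theorem}[{\cite[Thm.\ 3.1]{EKL95}}]\label{thm:ekl}
Let $P$ be a nef $\QQ$-Cartier divisor on a projective variety, and let $\kappa>0$. Suppose that $(P^r\cdot V)\ge(r\kappa)^r$ for every subvariety $V$ of dimension $r\ge1$ through a very general point. Then the Seshadri constant of $P$ at a very general point is at least $\kappa$.
\end{theorem}

\subsection{Singularities of pairs}
Let $X$ be a normal variety. Unless we say otherwise, a \textsl{valuation} is a positive rational multiple of the order of vanishing along a prime divisor over $X$ whose center meets the smooth locus. Its log discrepancy is denoted by $A(u)$.

A \textsl{$\QQ$-ideal} is a formal product $\fa=\prod\fa_i^{c_i}$ of nonzero ideal sheaves with nonnegative rational exponents. Effective $\QQ$-Cartier divisors are special cases. We say that $\fa$ is \textsl{log canonical} (lc) at a smooth point $x$ if $u(\fa)\le A(u)$ for every valuation $u$ whose center contains $x$. In this case, those $u$ for which equality holds are \textsl{lc places}, and their centers are \textsl{lc centers}.

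\begin{remark}[cf.\ {\cite[Prop.\ 9.2.26]{Laz04}}]\label{rem:general}
Suppose that each $\fa_i$ is the base ideal of a linear system. Replace $\fa_i^{c_i}$ by $c_i/q$ times the sum of $q$ general members of this system, where $q>c_i$. By Bertini's theorem on a log resolution, the resulting $\QQ$-divisor has the same non-klt locus and non-lc locus as $\fa$ on the smooth locus of $X$. Where they are lc, the two also have the same lc places.
\end{remark}

\begin{theorem}[{\cite[\S1.4, Thm.\ 4.16, Cors.\ 4.41 and 4.42]{Kol13}}]\label{thm:centers}
Let $(X,B)$ be a quasi-projective lc pair.
\begin{enumerate}[label=$(\roman*)$]
\item Every irreducible component of an intersection of lc centers is an lc center.
\item Let $E$ be a divisor over $X$ that is an lc place with center $Z$, and let $W\subseteq Z$ be an lc center. Then there is a dlt modification $(Y,B_Y)\to(X,B)$ on which $E$ appears, and a stratum $Q\subseteq E$ of $\lfloor B_Y\rfloor$ that maps onto $W$. The pair $(Y,B_Y)$ has simple normal crossings at the generic point of $Q$.
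\end{enumerate}
\end{theorem}

We use the second statement in the following form.

\begin{lemma}\label{lem:approx}
Let $\fa$ be a $\QQ$-ideal that is lc at a smooth point $x$. Let $u$ be an lc place with center $Z$, and let $W\subsetneq Z$ be an lc center containing $x$. Then there are lc places $u_\epsilon$ with center $W$, for $\epsilon\in\QQ_{>0}$, with the following property. For every finite-dimensional subspace $V\subseteq\cO_{X,x}$, there is a constant $C$ such that
\[
u(f)\le u_\epsilon(f)\le u(f)+C\epsilon\qquad\text{for all }f\in V\smallsetminus\{0\}.
\]
\end{lemma}

\begin{proof}
By Remark~\ref{rem:general}, we may assume that $\fa$ is a divisor, and after shrinking $X$ we may apply Theorem~\ref{thm:centers}$(ii)$ to $u=c\cdot\ord_E$. Let $w_1,\ldots,w_p$ be local equations for the components of $\lfloor B_Y\rfloor$ containing $Q$, where $w_1$ defines $E$. The monomial valuation $u_\epsilon$ with weights $(c,\epsilon,\ldots,\epsilon)$ is an lc place with center $W$. If $\bar f$ denotes the restriction of $f/w_1^{\ord_Ef}$ to $E$, then
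\[
u(f)\le u_\epsilon(f)\le u(f)+\epsilon\cdot\ord_Q\bar f.
\]
The map $f\mapsto(\ord_Ef,\ord_Q\bar f)$ is a valuation of rank two, so it takes only finitely many values on $V\smallsetminus\{0\}$.
\end{proof}

The next lemma is a form of inversion of adjunction.

\begin{lemma}\label{lem:lifts}
Let $x\in X$ be a smooth point, and let $B$ be an effective $\QQ$-divisor near $x$. Let $Z\ni x$ be the center of a valuation $u$ with $u(B)\ge A(u)$. Consider
\[
G=\sum c_i\divi(f_i)\qquad\text{and}\qquad G'=\sum c_i\divi(f_i'),
\]
where $c_i\in\QQ_{\ge0}$, and where $f_i,f_i'\in\cO_{X,x}\smallsetminus\cI_Z$ satisfy $f_i-f_i'\in\cI_Z$. If $B+G$ is lc at $x$, then so is $B+G'$.
\end{lemma}

\begin{proof}
Suppose not, and let $\theta\in[0,1)$ be the largest number such that $B+\theta G'$ is lc at $x$. Then $u$ is an lc place of $B+\theta G'$, and this divisor also has an lc center through $x$ that is contained in $\Supp G'$. By Theorem~\ref{thm:centers}$(i)$, it has an lc center $W$ with $x\in W\subseteq Z\cap\Supp G'$. Let $u_\epsilon$ be as in Lemma~\ref{lem:approx}. Since $u(f_i')=0$ and $u(\cI_Z)>0$, we have $u_\epsilon(f_i')<u_\epsilon(\cI_Z)$ for small $\epsilon$. It follows that $u_\epsilon(f_i)=u_\epsilon(f_i')$, and hence
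\[
A(u_\epsilon)-u_\epsilon(B+G)=-(1-\theta)\,u_\epsilon(G')<0.
\]
This contradicts the assumption on $B+G$.
\end{proof}

Finally, we need Kawamata's subadjunction \cite{Kaw98}, in the form due to Fujino and Hashizume. We only state it for curves.

\begin{theorem}[{\cite[Thm.\ 1.1]{FH23}}]\label{thm:subadj}
Let $X$ be a normal projective variety, and let $\Delta$ be an effective $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. Let $C\subseteq X$ be a curve of geometric genus $g$. Suppose that $(X,\Delta)$ is lc at the generic point of $C$, that $C$ is an lc center, and that $(X,\Delta)$ is not lc at $R\ge0$ given points of $C$. Then
\[
\bigl((K_X+\Delta)\cdot C\bigr)\ge2g-2+R.
\]
\end{theorem}

Indeed, the cited theorem writes the pullback of $K_X+\Delta$ to the normalization of $C$ as the sum of the canonical divisor, a nef divisor, and an effective divisor. The effective divisor has coefficient greater than $1$ at some point above each non-lc point.

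\subsection{Filtrations}
Let $W$ be a finite-dimensional vector space. Consider a function $w\colon W\smallsetminus\{0\}\to\RR$ that is invariant under scaling and satisfies $w(s+s')\ge\min\{w(s),w(s')\}$. It defines a finite filtration of $W$ by the subspaces $\{w\ge\tau\}$. A basis is \textsl{compatible} with $w$ if each of these subspaces is spanned by a subset of the basis. Compatible bases maximize $\sum w(s_i)$ among all bases. Any two filtrations have a common compatible basis \cite[Lem.\ 3.1]{AZ22}.

\begin{lemma}[cf.\ \cite{Fuj18}]\label{lem:count}
Let $W$ be an $N$-dimensional space of sections of a line bundle on a variety of dimension $d\ge1$. Fix $R\ge1$ smooth points, local coordinates at each of them, and real weights $\xi_1,\ldots,\xi_d>0$. Let $w(s)$ be the minimum over these points of the weighted order of $s$. If $s_1,\ldots,s_N$ is a basis compatible with $w$, then
\[
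\frac1N\sum_{i=1}^Nw(s_i)\ge\frac{d}{d+1}\Bigl(\frac{d!\,N\,\xi_1\cdots\xi_d}{R}\Bigr)^{1/d}-\sum_{l=1}^d\xi_l.
\]
\end{lemma}

\begin{proof}
Order the basis so that $w(s_i)$ is nondecreasing. The subspace $\{w>w(s_i)\}$ has codimension at least $i$. It is defined by the vanishing, at each point, of the coefficients of all monomials of weight at most $w(s_i)$. Attaching a unit cube to the exponent of each such monomial, we obtain
\[
i\le R\cdot\frac{\bigl(w(s_i)+\sum\xi_l\bigr)^d}{d!\,\xi_1\cdots\xi_d}.
\]
Now solve for $w(s_i)$, and use $\frac1N\sum_{i\le N}i^{1/d}\ge\frac d{d+1}N^{1/d}$.
\end{proof}

\section{Lower bounds for volumes and proof of Theorem \ref{thm:main}}\label{s:volume}

The following is an inequality of Severi type. The idea of proving such inequalities on \'etale covers is due to Pardini \cite{Par05}. The growth of local positivity on covers goes back to Koll\'ar \cite{Kol93}; see also \cite{DD19}.

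\begin{proposition}\label{prop:severi}
Let $Y$ be a smooth projective variety of general type and of dimension $d\ge1$, with generically large algebraic fundamental group. Then $\vol(Y)\ge d!/2^d$.
\end{proposition}

\begin{proof}
After replacing $Y$ by a resolution of its canonical model \cite{BCHM10}, we can write $K_Y=P+F$, where $P$ is a semiample and big $\QQ$-divisor and $F\ge0$. Write $pP\sim H+E$, where $p$ is a positive integer, $H$ is an ample Cartier divisor, and $E\ge0$. We use primes to denote pullbacks to covers. Fix $\kappa>0$.

\begin{step}
There is a connected \'etale cover $Y'\to Y$ on which $P'$ has Seshadri constant at least $\kappa$ at a very general point.
\end{step}

Fix $b>0$. The subvarieties $V\subseteq Y$ of $H$-degree at most $b$ form a bounded family. After stratifying its base, this family has simultaneous resolutions, which are topologically locally trivial. The images of the groups $\widehat\pi_1(\widetilde V)$ therefore lie in finitely many conjugacy classes of subgroups of $\widehat\pi_1(Y)$. Choose a finite quotient of $\widehat\pi_1(Y)$ in which each infinite subgroup among these has image of order at least $b$, and let $Y'$ be the corresponding Galois cover.

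Let $V'\subseteq Y'$ be a subvariety of dimension $r\ge1$ through a very general point, with image $V$. Either $V$ has $H$-degree greater than $b$, or $V'\to V$ has degree at least $b$. Since $V'\not\subseteq\Supp E'$ and $P'$ is nef, we obtain
\[
p^r(P'^r\cdot V')\ge(H'^r\cdot V')\ge b.
\]
For large $b$, Theorem~\ref{thm:ekl} applies.

\begin{step}
We have $P_2(Y')\le(2+2d/\kappa)^d\vol(Y')/d!$.
\end{step}

Let $z\in Y'$ be very general, and let $j$ be large and divisible. Apply \cite[Thm.\ 5.1.17]{Laz04} on the model on which $P'$ is ample. We see that $jP'$, and hence $jK_{Y'}$, separates jets of order $dq$ at $z$, where $q=\lfloor j\kappa/(2d)\rfloor$.

We now count leading monomials, as in the theory of Okounkov bodies \cite{LM09}. Let $\Gamma_m\subseteq\NN^d$ be the set of lowest exponents of Taylor expansions at $z$ of nonzero sections of $mK_{Y'}$, for the graded lexicographic order. Then $\Gamma_m$ has $P_m(Y')$ elements, and $\Gamma_j$ contains $\{0,\ldots,q-1\}^d$. Thus
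\[
\bigl\{q\gamma+\gamma'\bigm\vert\gamma\in\Gamma_2,\ \gamma'\in\{0,\ldots,q-1\}^d\bigr\}\subseteq\Gamma_{2q+j}.
\]
These sums are distinct, so $q^dP_2(Y')\le P_{2q+j}(Y')$. Letting $j\to\infty$ proves the claim.

To conclude, divide by the degree of the cover and apply Theorem~\ref{thm:kollar}. This gives $1\le(2+2d/\kappa)^d\vol(Y)/d!$, and $\kappa$ was arbitrary.
\end{proof}

We can now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:criterion}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $(d+1)^d/d!=\prod_{i\le d}(1+1/i)^i\le e^d$. By Proposition~\ref{prop:severi}, we may therefore take $v_d=(d+1)/(2e)$ in Theorem~\ref{thm:criterion}, so that
\[
\rho(s)=\min_{1\le d\le n}\Bigl(\frac{d^2}{d+1}+\frac d{2e}\,e^{s/d}\Bigr).
\]
We use three lower bounds for $\rho$.
\begin{enumerate}[label=$(\alph*)$]
\item For $s\ge n$, we have $\rho(s)\ge\frac n{2e}e^{s/n}$, since $de^{s/d}$ is decreasing in $d$ for $d\le s$.
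\item We have $\rho(s)\ge s/\beta-1$. Indeed, the tangent line at $\tau=1+\beta$ gives $e^\tau/(2e)\ge\tau/\beta-1$, and $d^2/(d+1)\ge d-1$.
\item We have $\rho(s)\ge(1+s)/2$, since $e^\tau\ge e\tau$.
\end{enumerate}
For $\beta<s_0\le3n$, we use $(a)$ on $[3n,\infty)$ and $(b)$ on $[s_0,3n]$ to obtain
\begin{equation}\label{eq:tail}
\exp\int_{s_0}^\infty\frac{ds}{\rho(s)}\le\exp(2e^{-2})\Bigl(\frac{3n}{s_0-\beta}\Bigr)^\beta<1.311\Bigl(\frac{3n}{s_0-\beta}\Bigr)^\beta.
\end{equation}
By $(c)$, the integral over $[0,2]$ is at most $\log9$. Taking $s_0=2$, we conclude that
\[
\exp\int_0^\infty\frac{ds}{\rho(s)}<9\cdot1.311\cdot2.27\cdot n^\beta<27n^\beta.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:limit}
The same computation turns a bound $\vol(Z)\ge c^dd!$ into birationality for $m\ge C(c)\,n^\gamma$, where $\gamma e^\gamma=1/c$. A smooth theta divisor of dimension $d$ has volume $(d+1)!$, so Proposition~\ref{prop:severi} cannot hold with any $c>1$. The exponent $0.567\ldots$ for $c=1$ is therefore the best that could be obtained in this way.
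\end{remark}

\section{Constructing singular divisors}\label{s:construct}

For the rest of the paper, we fix the following.

\begin{setup}\label{setup}
We replace the variety in Theorem~\ref{thm:criterion} by its canonical model \cite{BCHM10}. Thus $X$ has canonical singularities and $K\coloneqq K_X$ is ample. Fix a resolution $\pi\colon\widetilde X\to X$ that is an isomorphism over the smooth locus.

Choose a countable algebraically closed field $k_0\subseteq\CC$ over which $X$, $\pi$, and the countably many closed subsets excluded in Theorem~\ref{thm:criterion} are defined. We call a closed point of $X$ \textsl{generic} if it lies on no proper closed subset defined over $k_0$. Generic points are smooth, and $\Aut(\CC/k_0)$ permutes them transitively. If a subvariety contains one generic point, then such points are dense in it.

We also fix a real number $T>0$, then an integer $\ell>1+T$ such that $\ell K$ is a very ample Cartier divisor, and finally a small number $\eta>0$. Set
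\[
\lambda\coloneqq1+\eta\qquad\text{and}\qquad\delta\coloneqq n\ell\eta.
\]
\end{setup}

\subsection{Basis type ideals}
Let $Z\subseteq X$ be a subvariety of dimension $d\ge1$, and set $\nu(Z)=(K^d\cdot Z)^{1/d}$. Let $k=k(Z)$ be the smallest multiple of $\ell$ with $k\ge T/\eta$ for which the following hold:
\begin{enumerate}[label=$(\alph*)$]
\item every section in $W_Z\coloneqq H^0(Z,\cO_Z(kK))$ extends to $X$;
\item the sheaf $\cI_Z(kK)$ is globally generated; and
\item $N\coloneqq\dim W_Z$ satisfies $N\ge2$ and $(d!\,N)^{1/d}\ge k\,\nu(Z)/\lambda$.
\end{enumerate}

\begin{definition}
For $0\ne s\in W_Z$, let $\fa_s\subseteq\cO_X$ be the ideal of the zero scheme of $s$ in $Z$. The \textsl{basis type ideal} of a basis $\bs=(s_1,\ldots,s_N)$ of $W_Z$ is
\[
\fa(\bs)\coloneqq(\fa_{s_1}\cdots\fa_{s_N})^{1/(kN)}.
\]
A \textsl{lift} of $\fa(\bs)$ is a divisor
\[
\frac1{kNq}\sum_{i=1}^N\sum_{h=1}^q\divi(\tilde s_{ih})\sim_\QQ K,
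\]
where $q\ge1$ and each $\tilde s_{ih}\in H^0(X,kK)$ restricts to a nonzero scalar multiple of $s_i$. Lifts of products of powers of basis type ideals are defined by linearity.
\end{definition}

If $D$ is a lift of $\fa$, then $u(D)\ge u(\fa)$ for every valuation $u$. By $(a)$ and $(b)$, Remark~\ref{rem:general} applies to general lifts with large $q$.

Since $\fa_{s+s'}\subseteq\fa_s+\fa_{s'}$, the function $s\mapsto u(\fa_s)$ defines a filtration of $W_Z$. We call a basis \textsl{compatible with $u$} if it is compatible with this filtration. Such bases attain the maximum
\[
S_Z(u)\coloneqq\max_\bs u\bigl(\fa(\bs)\bigr).
\]

\subsection{The chain of centers}
A \textsl{system} $\cS_j$ is a list of positive-dimensional subvarieties $Z_0,\ldots,Z_{j-1}$ and rational numbers $a_0,\ldots,a_{j-1}\ge0$. Its \textsl{members} are the $\QQ$-ideals $\prod_{i<j}\fa(\bs_i)^{a_i}$, where $\bs_i$ runs over all bases of $W_i\coloneqq W_{Z_i}$. A member is \textsl{compatible} with a valuation if all of its bases are. The system is \textsl{lc at $x$} if all of its members are. A valuation $u$ is \textsl{tight} if
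\[
\sum_{i<j}a_iS_{Z_i}(u)=A(u).
\]

Suppose that $\cS_j$ is lc at $x$. Among valuations whose centers contain $x$, the tight ones are then exactly the lc places of members. Two tight valuations are lc places of a single member, namely of one that is compatible with both. By Theorem~\ref{thm:centers}$(i)$, if some tight valuation has a center containing $x$, then there is a smallest such center.

\begin{construction}\label{constr}
Let $x\in X$ be a generic point. Start with the empty system $\cS_0$ and with $Z_0=X$. Suppose that $\cS_j$ is lc at $x$, and that $Z_j\ni x$ has been defined and has positive dimension. Let $a_j$ be the largest number such that the system $\cS_{j+1}$ obtained by appending $(Z_j,a_j)$ is lc at $x$. Let $Z_{j+1}$ be the smallest center through $x$ of a valuation that is tight for $\cS_{j+1}$.

We check that this makes sense. The number $a_j$ is the infimum of the log canonical thresholds at $x$ of the $\fa(\bs_j)$ with respect to the members of $\cS_j$. These ideals vary in an algebraic family, which has simultaneous log resolutions after its base is stratified. The thresholds therefore take finitely many values. They are not all infinite, since some nonzero element of $W_j$ vanishes at $x$.

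Thus $a_j$ is rational, and there is a valuation $u$ that is tight for $\cS_{j+1}$, has center containing $x$, and satisfies $S_{Z_j}(u)>0$. The last condition implies that the center of $u$ is a proper subvariety of $Z_j$. Hence $Z_{j+1}\subsetneq Z_j$. It also follows that $a_j>0$, since $u$ cannot be tight for $\cS_j$.

The construction therefore ends with a chain
\[
X=Z_0\supsetneq Z_1\supsetneq\cdots\supsetneq Z_r=\{x\}.
\]
We write $d_j=\dim Z_j$, $\nu_j=\nu(Z_j)$, $k_j=k(Z_j)$, and $t_j=a_0+\cdots+a_{j-1}$. We write $Z_j(x)$ and $\cS_j(x)$ when the point $x$ varies.
\end{construction}

Because no bases were chosen, the centers behave like the leaves of foliations.

\begin{lemma}\label{lem:leaves}
The numbers $r$, $d_j$, and $a_j$ do not depend on the generic point $x$. If $x'\in Z_j(x)$ is generic, then $Z_i(x')=Z_i(x)$ for all $i\le j$. Moreover, $Z_j(x)$ is smooth at $x$.
\end{lemma}

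\begin{proof}
The construction commutes with the action of $\Aut(\CC/k_0)$, which gives the first statement.

We prove the second by induction on $i$. If the chains agree below the index $i\ge1$, then $\cS_i(x')=\cS_i(x)$. Now $Z_i(x)$ is the center of a tight valuation and contains $x'$. Thus $Z_i(x')\subseteq Z_i(x)$, and the two varieties have the same dimension.

Finally, choose a generic point $x'$ in the smooth locus of $Z_j(x)$. Then $Z_j(x')=Z_j(x)$ is smooth at $x'$. An automorphism of $\CC$ over $k_0$ taking $x'$ to $x$ gives the last statement.
\end{proof}

\begin{proposition}\label{prop:birational}
The linear system $\lvert mK_{\widetilde X}\rvert$ is birational for every integer $m>1+t_r$.
\end{proposition}

\begin{proof}
The associated map is defined over $k_0$, so it suffices to separate any two distinct generic points $x$ and $x'$. Let $j<r$ be the largest index with $x'\in Z_j(x)$. By Lemma~\ref{lem:leaves}, we have $\cS_{j+1}(x')=\cS_{j+1}(x)$, and $V\coloneqq Z_{j+1}(x')$ does not contain $x$.

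Let $u'$ be tight for $\cS_{j+1}(x)$ with center $V$, and let $u$ be tight for $\cS_r(x)$ with center $\{x\}$. Choose a member $\fa$ of $\cS_r(x)$ compatible with both. Then $\fa$ is lc at $x$, and we have $u(\fa)=A(u)$ and $u'(\fa)\ge A(u')$. For rational numbers $0<\epsilon'\ll\epsilon\ll1$, the non-klt locus of
\[
\fa^{1-\epsilon'}\cdot(\fm_x\cI_V)^\epsilon
\]
contains $x'$ and has $x$ as an isolated point. By Remark~\ref{rem:general}, the same is true of some effective divisor $D\sim_\QQ tK$ with $t<m-1$.

Write $K_{\widetilde X}=\pi^*K+F$, where $F\ge0$ is exceptional, and let $\cJ$ be the multiplier ideal of $\pi^*D+(m-1)F$. Since $(m-1-t)\pi^*K$ is nef and big, Nadel vanishing \cite[Thm.\ 9.4.8]{Laz04} gives $H^1(\widetilde X,\cO(mK_{\widetilde X})\otimes\cJ)=0$. Hence some section of $mK_{\widetilde X}$ vanishes at $x'$ but not at $x$.
\end{proof}

It remains to bound $t_r$. From now on, the generic point $x$ is fixed. We first show that a single filtration on each $W_i$ is enough to preserve the whole chain.

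\begin{lemma}\label{lem:nested}
There are valuations $u_1,\ldots,u_r$ with the following properties.
\begin{enumerate}[label=$(\roman*)$]
\item The valuation $u_j$ is tight for $\cS_j$ and has center $Z_j$.
\item For $i<h\le j$, every basis of $W_i$ compatible with $u_j$ is compatible with $u_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any $u_1$ satisfying $(i)$. Given $u_j$, choose a valuation $u'$ that is tight for $\cS_{j+1}$ and has center $Z_{j+1}$. Choose a member of $\cS_{j+1}$ compatible with $u_j$ and $u'$, so that both are lc places of this member. Lemma~\ref{lem:approx} gives lc places $u_\epsilon$ with center $Z_{j+1}$ that approximate $u_j$. These are tight for $\cS_{j+1}$.

Let $s\mapsto\tilde s$ be a linear lifting of $W_i$ to $H^0(X,k_iK)$. We have $u_\epsilon(\fa_s)=\min\{u_\epsilon(\tilde s),u_\epsilon(\cI_{Z_i})\}$, which converges to $u_j(\fa_s)$ uniformly in $s\in W_i\smallsetminus\{0\}$. The limit takes finitely many values. For small $\epsilon$, every subspace in the filtration defined by $u_j$ therefore occurs in the filtration defined by $u_\epsilon$. We set $u_{j+1}=u_\epsilon$.
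\end{proof}

\section{Multiplicity estimates}\label{s:estimates}

We now measure what is left over on $Z_j$. For $j<r$, set
\[
\sigma_j\coloneqq\frac1{\lambda^2}\cdot\frac{d_j}{d_j+1}\,\nu_j.
\]
Define numbers $y_j$ and $\hat y_j$ for $j<r$ by
\begin{equation}\label{eq:recursion}
y_0=0,\qquad\hat y_j=y_j+\frac{a_j\sigma_j}{d_j},\qquad y_{j+1}^{\,d_{j+1}}=\hat y_j^{\,d_j},\qquad y_{j+1}>0.
\end{equation}
The following is the main estimate.

\begin{proposition}\label{prop:key}
Let $j<r$ satisfy $t_j\le T$, and set $d=d_j$. Let $\Sigma\subseteq Z_j$ be a set of $R\ge1$ points at which $Z_0,\ldots,Z_j$ are smooth. Then there is a member $\fa$ of $\cS_j$, compatible with $u_j$ if $j\ge1$, with the following property. Let $D$ be any lift of $\fa$, and let $G$ be a nonnegative rational combination of effective Cartier divisors not containing $Z_j$. If $D+G$ is lc at a point $z\in\Sigma$, then
\[
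\mult_z(G\rvert_{Z_j})\le\lambda d\bigl(1-y_jR^{-1/d}\bigr).
\]
\end{proposition}

\begin{proof}
We test log canonicity against one monomial valuation, after changing the lifts.

\begin{step}
Choice of weights.
\end{step}

Set $g_j=1$. For $i<j$, define positive numbers $\zeta_i$ and $g_i$ by descending induction, using
\[
\zeta_i=y_{i+1}g_{i+1}=\hat y_ig_i.
\]
Set $\xi_l=R^{1/d}$ for $l\le d$, and $\xi_l=\zeta_i$ for $d_{i+1}<l\le d_i$. By \eqref{eq:recursion}, we have $g_i^{d_i}=g_{i+1}^{d_{i+1}}\zeta_i^{d_i-d_{i+1}}$, and therefore
\begin{equation}\label{eq:means}
g_i=(\xi_1\cdots\xi_{d_i}/R)^{1/d_i}.
\end{equation}
We also have
\[
a_i\sigma_ig_i-(d_i-d_{i+1})\zeta_i=d_{i+1}y_{i+1}g_{i+1}-d_iy_ig_i.
\]
Summing over $i<j$ and writing $\lvert\xi\rvert=\sum_{l=1}^n\xi_l$, we obtain
\begin{equation}\label{eq:telescope}
\sum_{i<j}a_i\sigma_ig_i=\lvert\xi\rvert-dR^{1/d}+dy_j.
\end{equation}

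\begin{step}
Choice of bases.
\end{step}

At each $z\in\Sigma$, choose regular parameters $x_1,\ldots,x_n$ on $X$ such that $Z_i$ is defined by $x_{d_i+1}=\cdots=x_n=0$ for all $i\le j$. Give $x_l$ the weight $\xi_l$. For $i<j$ and $s\in W_i$, let $w_i(s)$ be the minimum over $\Sigma$ of the weighted order of $s$ in the coordinates $x_1,\ldots,x_{d_i}$ on $Z_i$.

Choose a basis $\bs_i$ of $W_i$ compatible with both $w_i$ and $u_j$, and let $\fa$ be the resulting member. By Lemma~\ref{lem:count}, \eqref{eq:means}, and the choice of $k_i$, the average of $w_i/k_i$ over $\bs_i$ is at least
\begin{equation}\label{eq:average}
\lambda\sigma_ig_i-\frac{\eta}{T}\lvert\xi\rvert.
\end{equation}

\begin{step}
Changing the lifts.
\end{step}

Write $D=D_0+\cdots+D_{j-1}$, where $D_i$ is a lift of $\fa(\bs_i)^{a_i}$, and put $D_j=G$. Suppose that $\sum_{i\le j}D_i$ is lc at $z\in\Sigma$. Let $\ord_\xi$ be the monomial valuation on $\cO_{X,z}$ with weights $\xi_1,\ldots,\xi_n$.

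Near $z$, the divisor $D_i$ is a combination of divisors of functions $f\notin\cI_{Z_i}$. For each such $f$, choose $f'\in\cO_{X,z}$ with $f'\equiv f$ modulo $\cI_{Z_i}$, such that $\ord_\xi f'$ is at least the weighted order of $f\rvert_{Z_i}$. This is possible because the elements of $\cO_{Z_i,z}$ of at least a given weighted order form an ideal generated by monomials in $x_1,\ldots,x_{d_i}$. Let $D_i'$ be obtained from $D_i$ by replacing each $f$ with $f'$. Note that $D_0'=D_0$.

By Lemma~\ref{lem:nested}, we have $u_i(D_0+\cdots+D_{i-1})\ge A(u_i)$ for $1\le i\le j$. We apply Lemma~\ref{lem:lifts} for $i=j,j-1,\ldots,1$ in turn, with center $Z_i$ and with
\[
B=(D_0+\cdots+D_{i-1})+(D_{i+1}'+\cdots+D_j'),
\]
to replace $D_i$ by $D_i'$. We conclude that $\sum_{i\le j}D_i'$ is lc at $z$.

\begin{step}
Conclusion.
\end{step}

Log canonicity gives $\sum_{i\le j}\ord_\xi D_i'\le\lvert\xi\rvert$. This holds for real weights by continuity from the case of rational weights. By \eqref{eq:average} and $t_j\le T$, we obtain
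\[
\lambda\sum_{i<j}a_i\sigma_ig_i-\eta\lvert\xi\rvert+R^{1/d}\mult_z(G\rvert_{Z_j})\le\lvert\xi\rvert.
\]
Since $\lambda=1+\eta$, substituting \eqref{eq:telescope} gives the result.
\end{proof}

We apply Proposition~\ref{prop:key} twice. With one point, it bounds the leftover from above.

\begin{corollary}\label{cor:upper}
If $j<r$ and $t_j\le t\le\min\{t_{j+1},T\}$, then $y_j+(t-t_j)\sigma_j/d_j\le\lambda$.
\end{corollary}

\begin{proof}
By continuity, we may assume that $t$ is rational. By Lemma~\ref{lem:leaves}, we may take $\Sigma=\{x\}$ in Proposition~\ref{prop:key}, which gives a member $\fa$. Let $\bs_j$ be a basis of $W_j$ compatible with the order of vanishing at $x$ on $Z_j$. Let $D$ and $G$ be general lifts of $\fa$ and $\fa(\bs_j)^{t-t_j}$. Since $t-t_j\le a_j$, the divisor $D+G$ is lc at $x$. Lemma~\ref{lem:count} and Proposition~\ref{prop:key} now give
\[
\lambda(t-t_j)\sigma_j-\eta d_j\le\mult_x(G\rvert_{Z_j})\le\lambda d_j(1-y_j).
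\]
Dividing by $\lambda d_j$ gives the claim.
\end{proof}

With the points of a complete intersection, it shows that the leftover improves subadjunction.

\begin{proposition}\label{prop:lower}
If $j<r$ and $t_j\le T$, then
\[
(1+\delta+t_j)\,\nu_j\ge v_{d_j}+d_jy_j.
\]
\end{proposition}

\begin{proof}
For $j=0$, this follows from $\nu_0^n=\vol(X)$. Suppose that $j\ge1$, and write $Z$, $d$, and $\nu$ for $Z_j$, $d_j$, and $\nu_j$. Let $h\colon\widetilde Z\to Z$ be a resolution.

\begin{step}
Cutting $Z$ down to a curve.
\end{step}

Let $\Lambda\subseteq\lvert\ell K\rvert$ be the linear system spanned by $d$ general members. Its base locus meets $Z$ in a set $\Sigma$ of $R=(\ell\nu)^d$ distinct points. The locus in $Z$ where $Z_0,\ldots,Z_j$ are smooth is open and contains $x$, so we may assume that it contains $\Sigma$. Let $D\sim_\QQ t_jK$ be a general lift of the member given by Proposition~\ref{prop:key}. Then $D$ is lc at $x$, and it has $Z$ as an lc center.

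Now choose general members $H_1,\ldots,H_d\in\Lambda$. By Bertini's theorem, $h^*H_1\cap\cdots\cap h^*H_{d-1}$ is a smooth irreducible curve, and it maps birationally onto $C=Z\cap H_1\cap\cdots\cap H_{d-1}$. We have $(K\cdot C)=\ell^{d-1}\nu^d$ and $R=\ell(K\cdot C)$. By Fujita approximation and the Khovanskii--Teissier inequality \cite[Thms.\ 11.4.4 and 1.6.1]{Laz04}, we have
\[
\bigl(K_{\widetilde Z}\cdot(h^*K)^{d-1}\bigr)\ge\vol(Z)^{1/d}\,\nu^{d-1}\ge v_d\,\nu^{d-1}.
\]
The geometric genus $g$ of $C$ therefore satisfies
\begin{equation}\label{eq:genus}
2g-2\ge\bigl(v_d/\nu+(d-1)\ell\bigr)(K\cdot C).
\end{equation}

The curve $C$ passes through a general point of $Z$, and it is not contained in $H_d$. By Bertini's theorem on a log resolution, $D+H_1+\cdots+H_{d-1}$ is lc at the generic point of $C$. By Theorem~\ref{thm:centers}$(i)$, it has $C$ as an lc center.

\begin{step}
Applying subadjunction.
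\end{step}

Set $\mu_0=dy_j/(\ell\nu)-\eta d$. Let $\mu\in[0,1]$ be a rational number with $\mu<\mu_0$, and put
\[
G=H_1+\cdots+H_{d-1}+(1-\mu)H_d.
\]
At every $z\in\Sigma$, we have $\mult_z(G\rvert_Z)\ge d-\mu>\lambda d(1-y_jR^{-1/d})$. By Proposition~\ref{prop:key}, the divisor $D+G$ fails to be lc at all $R$ points of $\Sigma\subseteq C$. Theorem~\ref{thm:subadj} gives
\[
\bigl(1+t_j+(d-\mu)\ell\bigr)(K\cdot C)\ge2g-2+\ell(K\cdot C).
\]
Together with \eqref{eq:genus}, this shows that
\begin{equation}\label{eq:mu}
(1+t_j-\mu\ell)\,\nu\ge v_d.
\end{equation}
The inequality \eqref{eq:mu} also holds for $\mu=0$ regardless of the sign of $\mu_0$, by Theorem~\ref{thm:subadj} applied to $D+H_1+\cdots+H_{d-1}$ with no marked points. It fails for $\mu=1$, because $\ell>1+T$. Hence $\mu_0\le1$, and \eqref{eq:mu} holds for $\mu=\mu_0$. Since $d\ell\eta\le\delta$, the proposition follows.
\end{proof}

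\section{Proofs of Theorems \ref{thm:nef} and \ref{thm:criterion}}\label{s:proofs}

Both proofs use one function, which records the progress of Construction~\ref{constr}. Suppose that $t_r\ge T$. For $0<t\le T$ with $t_j\le t\le t_{j+1}$, set
\[
\Phi(t)\coloneqq-d_j\log y(t),\qquad\text{where}\qquad y(t)=y_j+(t-t_j)\frac{\sigma_j}{d_j}.
\]
By \eqref{eq:recursion}, the function $\Phi$ is well defined and continuous at the $t_j$. It is piecewise smooth and decreasing, and it tends to $\infty$ as $t\to0$. Corollary~\ref{cor:upper} gives
\begin{equation}\label{eq:floor}
\Phi(t)\ge-n\eta.
\end{equation}
On the interval $(t_j,t_{j+1})$, write $d=d_j$. We have
\begin{equation}\label{eq:derivative}
-\Phi'(t)=\frac{\sigma_j}{y(t)}=\sigma_j\,e^{\Phi(t)/d}.
\end{equation}
By Proposition~\ref{prop:lower},
\[
(1+\delta+t)\sigma_j=(1+\delta+t_j)\sigma_j+d\bigl(y(t)-y_j\bigr)\ge\frac1{\lambda^2}\cdot\frac d{d+1}\bigl(v_d+d\,y(t)\bigr).
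\]
Dividing by $y(t)$, we find that $-(1+\delta+t)\,\Phi'(t)\ge\lambda^{-2}\rho(\Phi(t))$. Integrating gives
\begin{equation}\label{eq:integrated}
\log\frac{1+\delta+t}{1+\delta}\le\lambda^2\int_{\Phi(t)}^\infty\frac{ds}{\rho(s)}\qquad\text{for }0<t\le T.
\end{equation}
Note that $\rho\ge\frac12$, and that $\rho$ grows exponentially, so the integral converges.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Set $I=\int_0^\infty ds/\rho(s)$, and choose $T$ with $e^I<1+T<m$. If $t_r\ge T$, then \eqref{eq:floor} and \eqref{eq:integrated} give
\[
\log\frac{1+\delta+T}{1+\delta}\le\lambda^2(I+2n\eta).
\]
As $\eta\to0$, we have $\delta\to0$ and $\lambda\to1$, so this is false for small $\eta$. For such $\eta$, we therefore have $1+t_r<1+T<m$, and Proposition~\ref{prop:birational} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Take $v_d=(d+1)/(2e)$ as in \S\ref{s:volume}. Set
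\[
s_0=\beta+2n^\alpha,\qquad T_1=2n^\alpha-1,\qquad T=T_1+s_0+\tfrac12.
\]
Then $1<s_0\le3n$ and $1+T<4n^\alpha+2\le m$. By Proposition~\ref{prop:birational}, it suffices to show that $t_r<T$ for small $\eta$. Suppose instead that $t_r\ge T$.

Since $(1-\alpha)\beta=\alpha$, the estimate \eqref{eq:tail} gives
\[
\exp\int_{s_0}^\infty\frac{ds}{\rho(s)}<1.311\cdot(3/2)^\beta\,n^\alpha<1.86\,n^\alpha<1+T_1.
\]
By \eqref{eq:integrated}, we therefore have $\Phi(T_1)<s_0$ when $\eta$ is small.

The canonical bundle of the original smooth variety is nef, so it is the pullback of $K$. Hence each $(K^{d_j}\cdot Z_j)$ is a positive integer, and $\nu_j\ge1$. By \eqref{eq:derivative} and $e^\tau\ge1+\tau$, we obtain
\[
-\lambda^2\,\Phi'(t)\ge\frac{d_j+\Phi(t)}{d_j+1}\ge\min\Bigl\{1,\frac{1+\Phi(t)}2\Bigr\}.
\]
On $[T_1,T]$, the function $\Phi$ takes values in $[-n\eta,s_0]$. Integrating over this interval gives
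\[
s_0+\frac12=T-T_1\le\lambda^2\Bigl(s_0-1+2\log\frac2{1-n\eta}\Bigr).
\]
Since $2\log2-1<\frac12$, this is a contradiction for small $\eta$.
\end{proof}

\end{document}
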